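\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\gr}{\operatorname{gr}}
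\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\renewcommand{\phi}{\varphi}
\title[Relative $K$-stability and extremal metrics]{Relative $K$-stability and extremal metrics beyond the anticanonical polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,L)$ be an $n$-dimensional polarized manifold with average scalar curvature $\bar R$ and extremal potential $\theta_X$. Suppose that $-(n+1)K_M-\max(\bar R+\theta_X)L$ is big. We prove that $c_1(L)$ contains an extremal metric if and only if $(M,L)$ is relatively $K$-polystable, and that stability can be checked on one divisorial valuation at a time. Neither symmetry nor uniformity is assumed. In particular, the original Yau--Tian--Donaldson conjecture holds on an explicit open cone of polarizations around $-K_M$ on every Fano manifold. Our hypothesis extends the polytope condition of Zhou and Zhu for toric manifolds. The constant $n+1$ is optimal for the valuative criterion in every dimension $n\ge2$.
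\end{abstract}

\maketitle

\section{Introduction}

The Yau--Tian--Donaldson conjecture predicts that a polarized manifold has a K\"ahler metric of constant scalar curvature exactly when it is $K$-polystable, and an extremal metric exactly when it is relatively $K$-polystable (\cite{T1}, \cite{D1}, \cite{Sz}). It is true for K\"ahler--Einstein metrics on Fano manifolds (\cite{CDS}, \cite{T2}) and for toric surfaces (\cite{D2}, \cite{CLS}). For a general polarization, existence is now known to be equivalent to stronger stability conditions (\cite{CC}, \cite{L2}, \cite{BJ4}, \cite{DZ}, \cite{Tr}), while a counterexample to the original statement is given in \cite{Liu}. Two questions remain. For which polarizations is the original conjecture true? And how can stability be verified without running through all test configurations (see \cite{De2}, \cite{TZ})? In this paper we give a numerical condition under which the conjecture holds and stability reduces to a criterion on single divisors.

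Our starting point is a theorem of Zhou and Zhu \cite{ZZ}. Consider an $n$-dimensional toric manifold whose polytope is given by $\langle l_i,x\rangle<\lambda_i$, with all $\lambda_i>0$. They proved relative $K$-stability for toric degenerations, and properness of the modified $K$-energy, provided that
\begin{equation}\label{zz}
\bar R+\|\theta_X\|\le \frac{n+1}{\lambda_i}\quad\text{for all } i.
\end{equation}
Here $\bar R$ is the average scalar curvature and $\theta_X$ is the potential, with mean zero, of the extremal vector field $X$ (\cite{FM}). If $D_i$ are the toric divisors, then $-K=\sum D_i$ and $L=\sum\lambda_iD_i$. So \eqref{zz} says that a certain combination of $K$ and $L$ is effective, and in this form it makes sense without a torus.

Let $(M,L)$ be any polarized manifold of dimension $n$. Put $V=L^n$ and $\bar R=-nK_M\cdot L^{n-1}/V$. Fix a maximal torus $T$ of $\operatorname{Aut}(M,L)/\C^*$, which may be trivial. We write $\Fut_X$ for the modified Futaki invariant, with the sign opposite to that of \cite{ZZ}. Thus $(M,L)$ is \emph{relatively $K$-polystable} if $\Fut_X\ge0$ for all normal ample $T$-equivariant test configurations, with equality only for products. A test configuration is \emph{special} if its central fibre is a normal variety.

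For a $T$-invariant prime divisor $F$ over $M$, let $A(F)$ be its log discrepancy and $S_L(F)=V^{-1}\int_0^\infty\operatorname{vol}(L-xF)\,dx$ its mean vanishing order. Let $S_\theta(F)$ be the mean vanishing order weighted by $\theta_X$ (see Section 1). Set
\begin{equation}\label{beta}
\beta(F)=A(F)+\frac{d}{dt}\Big|_{t=0}S_{L+tK_M}(F)+S_\theta(F).
\end{equation}
For $\theta_X=0$ this is the invariant of Dervan and Legendre \cite{DL}, divided by $V$. If moreover $L=-K_M$, it is the invariant $A-S$ of Fujita and Li (\cite{F}, \cite{L1}). A $T$-invariant valuation is \emph{of product type} if it is trivial on the field $\C(M)^T$ of invariant rational functions. These valuations come from the Lie algebra of $T$, and $\beta$ vanishes on them.

\begin{theorem}\label{main}
Let $(M,L)$ be an $n$-dimensional polarized manifold. Suppose that the class
\begin{equation}\label{N}
N=-(n+1)K_M-\max_M(\bar R+\theta_X)\,L
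\end{equation}
is big. Then the following are equivalent.
\begin{enumerate}
\item[(i)] The class $c_1(L)$ contains an extremal K\"ahler metric.
\item[(ii)] $(M,L)$ is relatively $K$-polystable.
\item[(iii)] $\beta(F)>0$ for every $T$-invariant prime divisor $F$ over $M$ which is not of product type.
\end{enumerate}
These conditions imply that $M$ is of Fano type. If $N$ is also nef, they are equivalent to:
\begin{enumerate}
\item[(iv)] $\Fut_X>0$ for every $T$-equivariant special test configuration which is not a product.
\end{enumerate}
\end{theorem}

On a toric manifold (iii) is empty, and strict inequality in \eqref{zz} makes $N$ big. This recovers the stability theorem of \cite{ZZ} in the strict case. For $L=-K_M$ the hypothesis reads $\max\theta_X<1$. The theorem then follows from the theory of K\"ahler--Einstein metrics and solitons (\cite{CDS}, \cite{T2}, \cite{LX}, \cite{F}, \cite{L1}, \cite{LXZ}, \cite{HL}, \cite{BLXZ}). That theory uses the proportionality of $L$ and $-K_M$ throughout. The point of Theorem \ref{main} is that an inequality between the two classes is enough.

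\begin{corollary}\label{csck}
Suppose that $-(n+1)K_M-\bar RL$ is big. Then $c_1(L)$ contains a K\"ahler metric of constant scalar curvature if and only if $(M,L)$ is $K$-polystable. If this class is also nef, it suffices to consider special test configurations.
\end{corollary}

On any Fano manifold, K\"ahler--Einstein or not, this hypothesis defines an open cone of polarizations containing $-K_M$.

Closely related conditions have been used before to obtain sufficient criteria. Dervan \cite{Der} proved $K$-stability when the class in Corollary \ref{csck} is nef and the $\alpha$-invariant exceeds $\bar R/(n+1)$. The method of \cite{ZZ} was extended to group compactifications in \cite{LZZ} and to spherical varieties in \cite{De1}. For a general polarization, Boucksom and Jonsson \cite{BJ3} express stability through probability measures on the set of divisorial valuations. The first step in our proof is to reduce such measures to their atoms.

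\begin{theorem}\label{ineq}
Suppose that $N$ is pseudoeffective. Let $(\cW,\cL)$ be a normal ample $T$-equivariant test configuration with central fibre $\sum b_iZ_i$. Let $v_i$ be the restriction of $b_i^{-1}\ord_{Z_i}$ to $\C(M)$, and extend $\beta$ homogeneously. Then
\[
\Fut_X(\cW,\cL)\ \ge\ \frac1V\sum_i b_i\,(\cL^n\cdot Z_i)\,\beta(v_i).
\]
Moreover, $(M,L)$ is relatively $K$-semistable if and only if $\beta(F)\ge0$ for all $T$-invariant prime divisors $F$ over $M$.
\end{theorem}

The idea is as follows. Zhou and Zhu subtract a tangent plane from a convex function, and then integrate by parts to write the Futaki invariant as a sum of nonnegative terms. Without a torus there are no affine functions to subtract. However, the filtration of a test configuration is still the minimum of the shifted filtrations of the $v_i$, and these play the role of the tangent planes. Boucksom and Jonsson used this comparison for the Ding functional of a Fano manifold (\cite{BJ3}). We show that the condition on $N$ gives the modified $K$-energy the monotonicity needed to use it. When $N$ is big the inequality has a positive remainder. The remainder forces a potential of zero energy slope on a semistable manifold to come from a single valuation. It also allows us to apply to that valuation the finite generation theorem of Liu, Xu and Zhuang \cite{LXZ}, for an auxiliary log Fano pair. The passage to metrics rests on the two recent preprints \cite{BJ4} and \cite{Tr}, whose results are stated in Section 1.

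For torus actions of complexity one the criterion is finite. In the K\"ahler--Einstein case this is due to Ilten and S\"u\ss\ \cite{IS}.

\begin{corollary}\label{cone}
Suppose that $N$ is nef and big and that $\dim T=n-1$, so that the closures of the general $T$-orbits form a pencil. Then $c_1(L)$ contains an extremal metric if and only if $\beta(D)>0$ for one general member $D$ of the pencil and for the components $D$ of the finitely many reducible or non-reduced members.
\end{corollary}

Some hypothesis is needed in Theorem \ref{main} even for Fano manifolds, because there are toric Fano manifolds with no extremal metric in $c_1(M)$ (\cite{HSY}). In fact the implication (iii)$\Rightarrow$(i) fails in each dimension $n\ge2$ if $n+1$ in \eqref{N} is replaced by any larger number (Proposition \ref{sharp}).

The paper is organized as follows. Section 1 recalls the non-Archimedean form of the modified $K$-energy. In Section 2 we decompose this functional. Section 3 finds valuations which satisfy a sharp minimum inequality, and Section 4 shows that they produce special test configurations. Theorems \ref{main} and \ref{ineq} are proved in Section 5. Section 6 treats actions of complexity one, and Section 7 contains the examples showing that $n+1$ is optimal.

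\section{A non-Archimedean version of the modified $K$-energy}

In this section we fix notation and state the results that we use from \cite{BHJ}, \cite{BJ1}--\cite{BJ4} and \cite{Tr}.

Our statements do not change if $L$ is replaced by a multiple. So we assume that $L$ is very ample and $T$-linearized. Write $R=\bigoplus R_m$, where $R_m=H^0(M,mL)=\bigoplus_\alpha R_{m,\alpha}$ is the weight decomposition, and put $d_m=\dim R_m$. The points $\alpha/m$ lie in the moment polytope $P$, on which $\theta_X$ is an affine function.

A valuation means a real valuation of $\C(M)$ which is trivial on $\C$. The trivial valuation is allowed. With the topology of pointwise convergence, the valuations form a subset of the compact Berkovich space $M^{\rm an}$. The log discrepancy $A$ is lower semicontinuous on $M^{\rm an}$ and is infinite outside this subset. There is a constant $C$ such that (\cite{JM}, \cite{BlJ})
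\begin{equation}\label{izumi}
0\le v(s)\le C\,mA(v),\qquad 0\ne s\in R_m .
\end{equation}
Let $\cV$ be the set of $T$-invariant valuations for which $v(s)/m$ is bounded.

Let $\cH$ be the set of functions on $M^{\rm an}$ of the form
\begin{equation}\label{FS}
\phi(w)=\frac1m\max_j\,(a_j-w(s_j)),
\end{equation}
where $a_j\in\Q$ and $s_j\in R_m$ are finitely many $T$-eigensections without common zero. Let $\overline{\cH}$ be its closure in the sup norm. The elements of $\cH$ correspond to the normal ample $T$-equivariant test configurations. After compactifying and pulling back, we may represent $\phi\in\cH$ by a normal variety $\cW$ dominating $M\times\PP^1$, with projection $\rho:\cW\to M$, and the relatively semiample $\Q$-line bundle
\[
\cL=\rho^*L+\sum b_i\phi(v_i)Z_i .
\]
Here $b_i,Z_i,v_i$ are as in Theorem \ref{ineq}. Each $v_i\in\cV$ is divisorial or trivial. For a $\Q$-divisor $H$ on $M$ put
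\[
\MA(\phi)=\frac1V\sum b_i(\cL^n\cdot Z_i)\delta_{v_i},\qquad
E(\phi)=\frac{\cL^{n+1}}{(n+1)V},\qquad E^H(\phi)=\frac{\rho^*H\cdot\cL^n}{V}.
\]
The measure $\MA(\phi)$ has mass one.

A function $\phi\in\overline{\cH}$ filters $R_m$ by $\chi_\phi(s)=\inf_w(w(s)+m\phi(w))$. Take a basis $s_j\in R_{m,\alpha_j}$ adapted to this filtration. For an affine function $g$ on $P$, set
\[
E_g(\phi)=\lim_{m\to\infty}\frac1{md_m}\sum_j g(\alpha_j/m)\chi_\phi(s_j).
\]
Then $E_1=E$, and $E_g$ is increasing in $\phi$ if $g\ge0$. Adding a constant $t$ to $\phi$ adds to $E_g$ the product of $t$ and the mean of $g$. The non-Archimedean modified $K$-energy is
\begin{equation}\label{M}
\cM(\phi)=\int A\,d\MA(\phi)+E^{K_M}(\phi)+E_{\bar R+\theta_X}(\phi).
\end{equation}
It is invariant under adding constants, and it vanishes on the product configurations given by $T$. By \cite[Section 7]{BHJ}, $\Fut_X\ge\cM$ on $\cH$, with equality when the central fibre is reduced. Also $\cM$ is homogeneous under base change, and a suitable base change makes the central fibre reduced. Hence relative $K$-semistability means that $\cM\ge0$ on $\cH$.

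Let $\cE\supset\overline{\cH}$ be the space of $T$-invariant $L$-plurisubharmonic functions of finite energy on $M^{\rm an}$, with its strong topology. Uniform convergence implies strong convergence. The functionals $E$, $E^H$, $E_g$ and $\int\phi\,d\MA(\phi)$ extend continuously to $\cE$. So does $\MA$, for the weak topology on measures. Thus \eqref{M} defines $\cM$ on $\cE$.

\begin{lemma}[\cite{BJ1}, \cite{BJ2}]\label{green}
{\rm(a)} If $\phi\le\psi$ in $\cE$, then $E(\phi)\le E(\psi)$, with equality only if $\phi=\psi$.

{\rm(b)} For $v\in\cV$ the function
\[
\phi_v(w)=\sup_{m\ge1,\ 0\ne s\in R_m}\frac{v(s)-w(s)}m
\]
belongs to $\overline{\cH}$. It satisfies $\phi_v\ge0$, $\phi_v(v)=0$ and $\MA(\phi_v)=\delta_v$, and
\begin{equation}\label{tangent}
\phi\le\phi_v+\phi(v)\qquad\text{for all }\phi\in\cE.
\end{equation}
\end{lemma}

The definitions give $\chi_{\phi_v}(s)=v(s)$. So $S(v):=E(\phi_v)$ is the mean vanishing order, and $S_\theta(v):=E_{\theta_X}(\phi_v)$ is its weighted version. By Lemma \ref{green},
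\begin{equation}\label{Slsc}
S(v)=\sup_{\phi\in\cH}\,(E(\phi)-\phi(v)).
\end{equation}
This formula extends $S$ to a nonnegative lower semicontinuous function on $M^{\rm an}$. We define
\[
\beta(v)=\cM(\phi_v)\in(-\infty,+\infty],\qquad v\in\cV.
\]
It is finite exactly when $A(v)$ is. By \cite{BJ3} it agrees with \eqref{beta} for $v=\ord_F$.

A special $T$-equivariant test configuration has potential $\phi_v+t$, where $v\in\cV$ is integer valued and is divisorial or trivial. Its central fibre is $\operatorname{Proj}\gr_vR$, and $\Fut_X=\beta(v)$. Conversely, such a valuation gives a special test configuration by the Rees construction if $\gr_vR$ is finitely generated and its $\operatorname{Proj}$ is normal. The configuration is a product if and only if $v$ is of product type. Indeed, by the maximality of $T$, both conditions say that $v$ is given on $R_{m,\alpha}\setminus\{0\}$ by a linear function of $(m,\alpha)$.

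The next statement is the weighted Yau--Tian--Donaldson correspondence of Boucksom and Jonsson, for the maximal torus $T$ and the weights $(1,\bar R+\theta_X)$.

\begin{theorem}[\cite{BJ4}]\label{BJ}
The class $c_1(L)$ contains an extremal metric if and only if $\cM\ge0$ on $\cE$, with equality only at the functions $\phi_v+t$ with $v$ of product type and $t\in\R$.
\end{theorem}

\begin{theorem}[\cite{Tr}; see also {\cite[Theorem 2.2]{TZ}}]\label{Tru}
Every $\phi\in\cE$ is the strong limit of a sequence $\phi_j\in\cH$ with $\int A\,d\MA(\phi_j)\to\int A\,d\MA(\phi)$. In particular $\cM(\phi_j)\to\cM(\phi)$.
\end{theorem}

\section{A decomposition of $\cM(\phi)$}

In this section $(M,L)$ is arbitrary. We write $\cM$ as an integral against $\MA(\phi)$ minus a functional whose monotonicity we can control. This replaces Lemmas 4.1 and 4.2 of \cite{ZZ}.

Fix $\lambda\in\Q$ such that $-K_M-\lambda L$ is big, and put
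\[
g=(n+1)\lambda-\bar R-\theta_X,\qquad c=\min_Pg .
\]
Let $\Delta\sim_\Q-K_M-\lambda L$ be any effective $\Q$-divisor. We assume nothing about its singularities or its invariance. Write $A_\Delta(w)=A(w)-w(\Delta)$.

\begin{lemma}\label{dec}
There is a functional $\cB$ on $\overline{\cH}$, continuous for the sup norm, such that $\cB(0)=0$, $\cB(\phi+t)=\cB(\phi)+\lambda t$, and
\begin{align}
\cB(\psi)-\cB(\phi)&\ge c\,(E(\psi)-E(\phi))&&\text{if }\phi\le\psi,\label{mono}\\
\cM(\phi)&=\int(A_\Delta+\lambda\phi)\,d\MA(\phi)-\cB(\phi)&&\text{for }\phi\in\cH,\label{dec1}\\
\beta(v)&=A_\Delta(v)-\cB(\phi_v)&&\text{for }v\in\cV.\label{dec2}
\end{align}
\end{lemma}

\begin{proof}
Represent $\phi\in\cH$ by $(\cW,\cL)$. Let $\Delta_\cW$ be the strict transform of $\Delta\times\PP^1$, and put $e(\phi)=V^{-1}\Delta_\cW\cdot\cL^n$. Since $\rho^*\Delta=\Delta_\cW+\sum b_iv_i(\Delta)Z_i$ and $\rho^*L=\cL-\sum b_i\phi(v_i)Z_i$, we have
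\begin{equation}\label{two}
\begin{split}
E^\Delta(\phi)&=e(\phi)+\int w(\Delta)\,d\MA(\phi)(w),\\
E^L(\phi)&=(n+1)E(\phi)-\int\phi\,d\MA(\phi).
\end{split}
\end{equation}
Clearly $e(0)=0$. As $n\Delta\cdot L^{n-1}/V=\bar R-n\lambda$, we also have $e(\phi+t)=e(\phi)+(\bar R-n\lambda)t$.

Suppose that $\phi\le\phi'$ in $\cH$. On a common model, $\cL'-\cL$ is an effective $\Q$-Cartier divisor supported in the central fibre. It contains no component of $\Delta_\cW$, and $\cL,\cL'$ are relatively nef. Therefore
\[
V(e(\phi')-e(\phi))=\sum_{i=0}^{n-1}\Delta_\cW\cdot(\cL'-\cL)\cdot\cL^i\cdot\cL'^{\,n-1-i}\ge0.
\]
So $e$ is increasing. It is then Lipschitz for the sup norm, and extends to $\overline{\cH}$ with the same properties.

Set $\cB=e+E_g$. The mean of $g$ is $(n+1)\lambda-\bar R$, so $\cB(\phi+t)=\cB(\phi)+\lambda t$. The functional $\cB-cE=e+E_{g-c}$ is increasing, which is \eqref{mono}. Substituting \eqref{two} and $E^{K_M}=-\lambda E^L-E^\Delta$ in \eqref{M} gives \eqref{dec1}.

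The same substitution gives \eqref{dec2}, once we know \eqref{two} for $\phi_v$. Approximate $\phi_v$ uniformly by elements of $\cH$. All terms of \eqref{two} converge, except possibly the integral of the unbounded function $w(\Delta)$. To treat it, let $\phi,\phi'\in\cH$, and let $\psi$ be a function of the form \eqref{FS}, not necessarily invariant, with line bundle $\cL_\psi$. Then
\[
V\int\psi\,(d\MA(\phi)-d\MA(\phi'))=\sum_{i=0}^{n-1}(\cL-\cL')\cdot(\cL_\psi-\rho^*L)\cdot\cL^i\cdot\cL'^{\,n-1-i}.
\]
The divisor $\cL-\cL'$ lies between $\pm\|\phi-\phi'\|_\infty$ times the central fibre. The classes $\cL_\psi,\rho^*L,\cL,\cL'$ are relatively nef. So the right side is at most $2nV\|\phi-\phi'\|_\infty$ in absolute value. Letting $\phi'\to\phi_v$, we get
\[
\Big|\int\psi\,d\MA(\phi)-\psi(v)\Big|\le2n\|\phi-\phi_v\|_\infty .
\]
Choose $k$ with $kL-\Delta$ ample. Then $\psi(w)=\max\{-w(\Delta)/k,-t\}$ has the form \eqref{FS}. For a large integer $t$ it equals $-w(\Delta)/k$ at $v$ and at the atoms of $\MA(\phi)$. Hence $\int w(\Delta)\,d\MA(\phi)\to v(\Delta)$ as $\phi\to\phi_v$ uniformly.
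\end{proof}

\begin{proposition}\label{key}
For every $\phi\in\cH$,
\begin{equation}\label{keyineq}
\cM(\phi)\ge\int\beta\,d\MA(\phi)+c\int\big(S(v)+\phi(v)-E(\phi)\big)\,d\MA(\phi)(v).
\end{equation}
The last integrand is nonnegative.
\end{proposition}

\begin{proof}
Let $v$ be an atom of $\MA(\phi)$. By \eqref{tangent} and \eqref{mono},
\[
\cB(\phi_v)+\lambda\phi(v)-\cB(\phi)\ge c\,(S(v)+\phi(v)-E(\phi)).
\]
By \eqref{dec2} the left side equals $A_\Delta(v)+\lambda\phi(v)-\cB(\phi)-\beta(v)$. Now integrate and use \eqref{dec1}. The last assertion follows from \eqref{Slsc}.
\end{proof}

We also need the comparison between two valuations. For $v,w\in\cV$ put
\[
G(v,w)=S(w)+\phi_v(w)-S(v).
\]
Fix an integer $r\ge2$ such that $r\lambda\in\Z$ and $|r(-K_M-\lambda L)|$ is not empty. The base ideal $\fa$ of this linear system is $T$-invariant. Put
\[
A'(w)=A(w)-w(\fa)/r .
\]

\begin{lemma}\label{twoval}
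Let $v,w\in\cV$ have finite log discrepancy. Then
\begin{align}
A'(v)&\ge\beta(v)+c\,S(v),\label{one}\\
A'(w)+\lambda\phi_v(w)-A'(v)&\ge\beta(w)-\beta(v)+c\,G(v,w).\label{pair}
\end{align}
\end{lemma}

\begin{proof}
Take for $r\Delta$ a member of the linear system which is general enough that $A_\Delta=A'$ at $v$ and at $w$. Apply \eqref{mono} to $0\le\phi_v$ and to $\phi_v\le\phi_w+\phi_v(w)$, and use \eqref{dec2}.
\end{proof}

\section{Sharp valuations}

In this section and the next we assume that $N$ is big. We show that the valuations which obstruct stability can be chosen to satisfy a quantitative minimum inequality.

Since bigness is an open condition, we can choose $\lambda$ in Section 2 with $c>0$. Then $(n+1)\lambda>\bar R$. Intersecting the big class $-K_M-\lambda L$ with $L^{n-1}$ gives $\bar R>n\lambda$. Hence $\lambda>0$.

For $v,w\in\cV$ put
\[
d(v,w)=\phi_v(w)+\phi_w(v).
\]
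The definitions give $\phi_u(w)\le\phi_u(v)+\phi_v(w)$, and $|v(s)-w(s)|\le m\,d(v,w)$ for $0\neq s\in R_m$. So $d$ is a metric on $\cV$. It is complete, because a Cauchy sequence converges pointwise to an invariant valuation, uniformly on the numbers $v(s)/m$. For this metric the functions $S$ and $\phi_u$ are Lipschitz, $w(\fa)$ is continuous, and $A$ is lower semicontinuous.

\begin{lemma}\label{gap}
For $v,w\in\cV$ we have $G(v,w)\ge d(v,w)/(n+1)$. In particular $S(w)>0$ if $w$ is not trivial.
\end{lemma}

\begin{proof}
On $R_m$ consider the filtrations
\[
F_1^t=\{s:v(s)\ge t\}\ \subset\ F_2^t=\{s:w(s)+m\phi_v(w)\ge t\}.
\]
For a subspace $W\subset R_m$ let
\[
\delta(W)=\int_0^\infty\dim\frac{F_2^t\cap W}{F_1^t\cap W}\,dt .
\]
This is the difference of the total weights of the two filtrations on $W$. It increases with $W$, and $\delta(R_m)/(md_m)\to G(v,w)$.

Fix $0\ne s\in R_k$ and put $x=\phi_v(w)+(w(s)-v(s))/k\ge0$. Multiplication by $s$ shifts the first filtration by $v(s)$ and the second by $v(s)+kx$. Thus
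\[
\delta(R_m)\ge\delta(sR_{m-k})=\delta(R_{m-k})+kx\,d_{m-k}.
\]
Iterating, $\delta(R_m)\ge kx\sum_{1\le j\le m/k}d_{m-jk}$. Since $d_m\sim Vm^n/n!$, it follows that $G(v,w)\ge x/(n+1)$. The supremum of $x$ over $k$ and $s$ is $d(v,w)$. For the last assertion take $v$ trivial.
\end{proof}

We shall use the condition
\begin{equation}\label{klt}
(M,\fa^{1/r})\ \text{ is klt}.
\end{equation}
It implies $A'\ge\kappa A$ for some $\kappa>0$. By \eqref{izumi} it then implies $A'\ge\kappa'S$ for some $\kappa'>0$.

\begin{definition}
A nontrivial $v\in\cV$ with $A(v)<\infty$ is called \emph{sharp} if there is $\epsilon>0$ such that
\begin{equation}\label{sh}
A'(w)+\lambda\phi_v(w)\ge A'(v)+\epsilon\,d(v,w)\qquad\text{for all }w\in\cV.
\end{equation}
\end{definition}

\begin{proposition}\label{find}
{\rm(a)} If $\beta(F)\ge0$ for all $T$-invariant prime divisors $F$ over $M$, then \eqref{klt} holds.

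{\rm(b)} If $\beta\ge0$ on $\cV$, then every nontrivial $v\in\cV$ with $\beta(v)=0$ is sharp.

{\rm(c)} If \eqref{klt} holds and $\beta(u)<0$ for some $u\in\cV$, then there is a sharp valuation $v$ with $\beta(v)<0$.
\end{proposition}

\begin{proof}
Condition \eqref{klt} can be checked on the invariant divisors of an equivariant log resolution of $\fa$. So (a) follows from \eqref{one} and Lemma \ref{gap}. Part (b) follows from \eqref{pair} and Lemma \ref{gap}, with $\epsilon=c/(n+1)$.

For (c), choose $\eta>0$ with $2\eta<\min\{\lambda,c,\kappa'\}$, and set
\[
f(w)=A'(w)-2\eta S(w)+(\lambda-2\eta)\phi_u(w).
\]
This function is nonnegative and lower semicontinuous on the complete space $(\cV,d)$, and it is finite at $u$. By Ekeland's variational principle \cite{Ek} there is $v\in\cV$ with $f(v)\le f(u)$ and
\[
f(w)\ge f(v)-\frac\eta{n+1}d(v,w)\ge f(v)-\eta G(v,w)\qquad\text{for all }w\in\cV.
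\]
In particular $A(v)<\infty$. Since $\phi_u(w)-\phi_u(v)\le\phi_v(w)$, the last inequality gives
\[
A'(w)+\lambda\phi_v(w)-A'(v)\ge\eta G(v,w).
\]
Thus \eqref{sh} holds by Lemma \ref{gap}. The inequality $f(v)\le f(u)$ reads
\[
A'(v)+\lambda\phi_u(v)-A'(u)\le2\eta G(u,v).
\]
Comparing with \eqref{pair}, we find $\beta(v)\le\beta(u)<0$. In particular $v$ is not trivial.
\end{proof}

\section{Finite generation for sharp valuations}

In this section we turn sharp valuations into test configurations.

\begin{proposition}\label{fg}
Assume \eqref{klt}, and let $v$ be sharp. Then $v$ is an interior point of a cone $\Lambda\cong\R_{\ge0}^p$ of $T$-invariant quasi-monomial valuations. There is an open subcone $U\subset\Lambda$ containing $v$ such that $\beta$ is linear on $U$ and every integral point of $U$ defines a special $T$-equivariant test configuration.
\end{proposition}

We use three results from birational geometry. A \emph{complement} of a pair $(M,B)$ is an effective $\Q$-divisor $\Gamma$ such that $(M,B+\Gamma)$ is log canonical and $K_M+B+\Gamma\sim_\Q0$.

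\smallskip
\noindent{\bf(A)} (\cite{JM}, \cite[Theorem 1.1]{X}.) Let $\fc_\bullet$ be a graded sequence of ideals on $M$, and put $w(\fc_\bullet)=\inf_m w(\fc_m)/m$. Then
\[
\sup_m\,m\lct(\fc_m)=\inf_w A(w)/w(\fc_\bullet).
\]
If this number is finite, the infimum is attained by a quasi-monomial valuation.

\smallskip
\noindent{\bf(B)} (\cite[Theorem 1.7]{Bi}.) Given $n$ and a finite set $I\subset[0,1]\cap\Q$, there is an integer $\ell_0$ with the following property. Let $M'$ be an $n$-dimensional $\Q$-factorial projective variety of Fano type. Let $B'$ have coefficients in $I\cup\{1-1/\ell:\ell\ge1\}$, and suppose that $(M',B')$ has a complement. Then there is $B^+\ge B'$ such that $(M',B^+)$ is log canonical and $\ell_0(K_{M'}+B^+)\sim0$. The statement in \cite{Bi} assumes that $-(K_{M'}+B')$ is nef. One reduces to that case by running a minimal model program for this divisor and pulling back the complement, as in \cite[6.1]{Bi}.

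\smallskip
\noindent{\bf(C)} (\cite[Theorem 4.2]{LXZ}.) Let $(M,\Delta)$ be klt with $-(K_M+\Delta)$ ample. Let $(Y,\Sigma)$ be a log smooth model of it on which $v$ is monomial. Suppose that there is a complement $\Gamma$ with $A_{\Delta+\Gamma}(v)=0$, whose strict transform on $Y$ dominates an effective ample $\Q$-divisor containing no stratum of $\Sigma$. Then the graded ring of $v$ on the section ring of a multiple of $-(K_M+\Delta)$ is finitely generated, and the resulting degeneration of $(M,\Delta)$ is klt. In particular its underlying variety is normal.

\smallskip
For any valuation $w$ with $A(w)<\infty$, define $w^T(s)=\min_{t\in T}w(t\cdot s)$. On a finite set of sections, $w^T$ agrees with a general translate of $w$. So $w^T$ is an invariant valuation in the closure of the orbit of $w$. It follows that
\begin{equation}\label{wT}
w^T\in\cV,\qquad A(w^T)\le A(w),\qquad w^T(\fb)=w(\fb)\ \text{ for invariant ideals }\fb .
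\end{equation}
If $w$ is quasi-monomial, then so is $w^T$. Indeed, $w^T$ is the restriction of the Gauss extension of $w$ under the action map $T\times M\to M$. Quasi-monomial valuations are the Abhyankar valuations (\cite{JM}), and the Abhyankar property passes to Gauss extensions and to subfields.

\begin{lemma}\label{qm}
Assume \eqref{klt}. Then every sharp valuation $v$ is quasi-monomial.
\end{lemma}

\begin{proof}
Let $I_t=\{f:v(f)\ge t\}$ be the valuation ideal sheaves of $v$. The ideals $\fc_m=\fa^mI_{mrA'(v)}$ form an invariant graded sequence. For a nontrivial $w\in\cV$ put $a=\lim_{t\to\infty}w(I_t)/t$. Then
\[
A(w)-w(\fc_\bullet)/r=A'(w)-aA'(v).
\]
If $a=0$, this is positive by \eqref{klt}. If $a>0$, taking powers of a section $s$ shows that $w(s)\ge a\,v(s)$. So $\phi_v(w/a)=0$, and \eqref{sh} gives
\[
A'(w)-aA'(v)\ge\epsilon a\,d(v,w/a).
\]
For $w=v$ we have $a=1$. Thus $A(w)/w(\fc_\bullet)\ge1/r$ on $\cV$, with equality exactly at the multiples of $v$. By \eqref{wT} the infimum over all valuations is also $1/r$. By (A) it is attained at a quasi-monomial valuation $w$, and hence at $w^T$. So $v$ is a multiple of $w^T$.
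\end{proof}

We next choose an equivariant model. The manifold $M$ is equivariantly birational to $Z\times(\PP^1)^{\dim T}$, where $T$ acts trivially on $Z$. An invariant valuation has the form
\[
v\Big(\sum f_\alpha t^\alpha\Big)=\min_\alpha\,(v(f_\alpha)+\langle\xi,\alpha\rangle),\qquad f_\alpha\in\C(Z).
\]
If $v$ is quasi-monomial, so is its restriction to $\C(Z)$. For a suitable smooth projective $Z$, the valuation $v$ is therefore monomial with respect to an invariant simple normal crossing divisor. Now take an equivariant resolution, followed by a toroidal modification (\cite[Section 3]{JM}). We obtain an equivariant projective birational morphism $\pi:Y\to M$ from a smooth variety, and an invariant simple normal crossing divisor $\Sigma$ on $Y$, with two properties.
\begin{itemize}
\item $\Sigma$ contains the exceptional locus, and $\fa\cdot\mathcal O_Y$ is the ideal of a divisor supported in $\Sigma$.
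\item $v$ is monomial at the generic point $\zeta$ of a stratum $\{y_1=\dots=y_p=0\}$ of $\Sigma$, with positive weights which are linearly independent over $\Q$.
\end{itemize}
Let $\Lambda\cong\R_{\ge0}^p$ be the cone of monomial valuations at $\zeta$. It is contained in $\cV$. The function $A$ is linear on $\Lambda$, and $w\mapsto w(D)$ is continuous and concave for every effective divisor $D$.

The following approximation argument is taken from \cite[Section 3]{LXZ}.

\begin{lemma}\label{compl}
Let $B$ be an effective $\Q$-divisor with $-(K_M+B)$ ample. Suppose that there are complements $\Gamma_j$ such that $(M,B+\Gamma_j)$ is klt and $A_{B+\Gamma_j}(v)\to0$. Then there is a complement $\Gamma$ with $A_{B+\Gamma}(v)=0$.
\end{lemma}

\begin{proof}
The functions $A_j=A_{B+\Gamma_j}$ are convex and homogeneous on $\Lambda$, and $0\le A_j\le A$. So they have a common Lipschitz constant $C$ on a conical neighbourhood of $v$. Take $\ell_0$ from (B) for the coefficients of $B$, and fix an integer $\ell>\ell_0$.

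By Kronecker's theorem the points $qv$, with $q$ large, are dense in $\R^p/\Z^p$. We can therefore find finitely many integral points $e_i$ in the neighbourhood, and numbers $q_i>0$, such that the vectors $e_i-q_iv$ have length less than $1/(2\ell C)$ and their convex hull contains $0$. Then $v$ lies in the cone spanned by the $e_i$. Each $e_i$ is a positive integer multiple of $\ord_{F_i}$ for a prime divisor $F_i$ over $M$. For a fixed large $j$,
\[
A_j(\ord_{F_i})\le q_iA_j(v)+C|e_i-q_iv|<1/\ell\qquad\text{for all }i.
\]

By \cite[Corollary 1.4.3]{BCHM} there is a $\Q$-factorial model $M'\to M$ whose exceptional divisors are exactly those $F_i$ which are exceptional. It is of Fano type. Indeed, for small $t>0$ the crepant pullback of $(M,B+(1-t)\Gamma_j)$ is a klt pair with effective boundary and nef and big anti-log-canonical divisor.

Let $B'$ be the strict transform of $B$, with the coefficient of each $F_i$ raised to $1-1/\ell$ if it is smaller. The crepant pullback of $B+\Gamma_j$ dominates $B'$, so $(M',B')$ has a complement. Take $B^+$ from (B). Its coefficient along $F_i$ lies in $\ell_0^{-1}\Z$ and exceeds $1-1/\ell_0$, so it equals $1$. The image of $B^+$ in $M$ is $B+\Gamma$ for a complement $\Gamma$. The nonnegative convex homogeneous function $A_{B+\Gamma}$ vanishes at every $e_i$, and hence at $v$.
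\end{proof}

\begin{proof}[Proof of Proposition \ref{fg}]
Take $(Y,\Sigma)$ and $\Lambda$ as above. We first construct a complement as in (C), and then study the valuations near $v$.

\emph{Step 1: adding an ample divisor on $Y$.} Let $H$ be very ample on $Y$. For a large integer $k$ the linear system $|k\pi^*L-H|$ is not empty, so it has a $T$-invariant member $\Theta$. Let $\fd$ be the base ideal of the invariant linear system $\pi_*(\Theta+|H|)\subset|kL|$. Evaluating $w\in\cV$ on a member which computes $v(\fd)$, we see that
\[
w(\fd)-v(\fd)\le k\,\phi_w(v).
\]
Decrease $\epsilon$ in \eqref{sh} so that it is rational, $\epsilon<\min\{\lambda,1\}$, and $(M,\fe)$ is klt, where $\fe=\fa^{1/r}\fd^{\epsilon/k}$. Put $\lambda'=\lambda-\epsilon$ and $A''(w)=A(w)-w(\fe)$. Then \eqref{sh} gives
\begin{equation}\label{sh2}
A''(w)+\lambda'\phi_v(w)\ge A''(v)>0\qquad\text{for all }w\in\cV.
\end{equation}

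\emph{Step 2: sections vanishing along $v$.} Let $0<\tau<A''(v)/\lambda'$. Let $\fb_m$ be the base ideal of the invariant space $\{s\in R_m:v(s)\ge m\tau\}$. We claim that
\begin{equation}\label{claim}
\lambda'w(\fb_\bullet)\le A''(w)
\end{equation}
for every valuation $w$ with $A(w)<\infty$. By \eqref{wT} we may assume $w\in\cV$. The closure $Q$ of the set of points $(v(s)/m,w(s)/m)$, for $0\ne s\in R_m$, is compact. It is convex because sections can be multiplied. Suppose that $Q$ misses the quadrant
\[
\{(x,y):x\ge A''(v)/\lambda',\ y\le A''(w)/\lambda'\}.
\]
Strict separation then gives $t\ge0$ with $\lambda'\max_Q(x-ty)<A''(v)-tA''(w)$. The maximum equals $\phi_v(tw)$, so this contradicts \eqref{sh2} for $tw$. Hence $Q$ meets the quadrant, and \eqref{claim} follows.

Apply (A) to the sequence $\fe^m\fb_{\lambda'm}$, with $m$ divisible. By \eqref{claim}, for each $\eta>0$ there are arbitrarily large $m$ for which $(M,(\fe\,\fb_m^{\lambda'/m})^{1-\eta})$ is klt. Also $(M,\fe^{1+\kappa})$ is klt for a fixed small $\kappa>0$. Interpolating between the two, we find that $(M,\fe\,\fb_m^{q/m})$ is klt for $q=\lambda'(1-\eta)\kappa/(\kappa+\eta)$. Now let $\eta\to0$ and $\tau\to A''(v)/\lambda'$. We get rational numbers $q_j<\lambda'$, integers $m_j>\lambda'$, and linear subsystems of $|m_jL|$ with base ideals $\fb^{(j)}$, such that
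\[
(M,\fe\,(\fb^{(j)})^{q_j/m_j})\ \text{ is klt},\qquad \frac{q_j}{m_j}\,v(\fb^{(j)})\to A''(v).
\]

\emph{Step 3: the complement.} Choose very general members $\Delta_1\in|r(-K_M-\lambda L)|$ and $H_1\in|H|$. Put
\[
\Delta=\frac1r\Delta_1,\qquad B=\Delta+\frac\epsilon k\pi_*(\Theta+H_1).
\]
Then $-(K_M+B)\sim_\Q\lambda'L$. The coefficients $1/r$, $\epsilon/k$ and $q_j/m_j$ are less than one. By Bertini's theorem, $(M,B;(\fb^{(j)})^{q_j/m_j})$ is klt for all $j$ at once. Let $\Gamma_j$ be the sum of $q_j/m_j$ times a general member of the $j$-th system and a general effective $\Q$-divisor in the class $(\lambda'-q_j)L$ with small coefficients. Then $\Gamma_j$ is a complement of $(M,B)$, the pair $(M,B+\Gamma_j)$ is klt, and
\[
0\le A_{B+\Gamma_j}(v)\le A''(v)-\frac{q_j}{m_j}v(\fb^{(j)})\to0.
\]

Lemma \ref{compl} gives a complement $\Gamma$ with $A_{B+\Gamma}(v)=0$. The divisor $B-\Delta+\Gamma$ is a complement of the klt pair $(M,\Delta)$. Its strict transform dominates $(\epsilon/k)H_1$, which is ample and contains no stratum of $\Sigma$. Since $\Delta_1$ is general, $(Y,\Sigma)$ is a log smooth model of $(M,\Delta)$. Finally, $-(K_M+\Delta)\sim_\Q\lambda L$. So (C) applies. After replacing $L$ by a multiple, $\gr_vR$ is finitely generated and $M_0=\operatorname{Proj}\gr_vR$ is a normal variety.

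\emph{Step 4: nearby valuations} (compare \cite[Section 2]{LXZ}). Trivialize $\pi^*L$ at $\zeta$. For $w$ in the interior of $\Lambda$, initial forms embed $\gr_wR_m$ in $\C(\zeta)[y_1,\dots,y_p]$, compatibly with products. The initial form of a section $s$ for $v$ is a single term, whose exponent we call $\nu(s)\in\Z^p$.

Choose finitely many eigensections whose initial forms generate $\gr_vR$. For $w$ in a small open convex cone $U$ around $v$, each of them has the same initial form for $w$ as for $v$. The same then holds for their monomials. Choose monomials $s_j\in R_{m,\alpha_j}$ whose initial forms are a basis of $\gr_vR_m$. They form a basis of $R_m$ adapted to every $w\in U$, and
\begin{equation}\label{lin}
w(s_j)=\langle w,\nu(s_j)\rangle,\qquad|\nu(s_j)|\le Cm .
\end{equation}
Thus $\gr_wR=\gr_vR$, and each integral $w\in U$ defines a special equivariant test configuration with central fibre $M_0$.

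For such $w$, the invariant $\beta(w)=\Fut_X$ depends linearly on the coefficients in the expansions of $\sum_jw(s_j)$ and $\sum_j\theta_X(\alpha_j/m)w(s_j)$. By \eqref{lin} it is the restriction of a linear function of $w$. By homogeneity this holds at all rational points of $U$. Also \eqref{lin} shows that $\phi_w$ depends continuously on $w\in U$ in the sup norm. So $\beta$ is continuous on $U$ by \eqref{dec2}, and therefore linear.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{ineq}}

In this section we combine the preceding results.

\begin{proof}[Proof of Theorem \ref{ineq}]
Let $\lambda_0=\max(\bar R+\theta_X)/(n+1)$. For every rational $\lambda<\lambda_0$ the class $-K_M-\lambda L$ is big. So \eqref{keyineq} holds with $c=(n+1)(\lambda-\lambda_0)$. Letting $\lambda\to\lambda_0$ gives
\[
\Fut_X(\cW,\cL)\ge\cM(\phi)\ge\int\beta\,d\MA(\phi).
\]
This is the stated inequality, and it shows that $\beta\ge0$ on divisors implies relative $K$-semistability. Conversely, if $\cM\ge0$ on $\cH$, then $\beta(v)=\cM(\phi_v)\ge0$ for all $v\in\cV$, by Theorem \ref{Tru}.
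\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (i) implies (ii) by \cite{SS}, and it implies (iii) by Theorem \ref{BJ}. Each of (ii) and (iii) implies (iv), by Section 1. Each of them also implies that $\beta\ge0$ on invariant divisors; for (ii) this is Theorem \ref{ineq}. Hence each implies \eqref{klt}, by Proposition \ref{find}(a). In that case $(M,\Delta)$ is klt for general $r\Delta\in|r(-K_M-\lambda L)|$, so $M$ is of Fano type.

If $N$ is nef and big, then \eqref{klt} holds for suitable $\lambda$ and $r$ with no stability assumption. Indeed, by Kodaira's lemma there is an effective divisor $D$ such that $-K_M-\lambda_0L-tD$ is ample for all small $t>0$. Fix a rational such $t$ with $(M,tD)$ klt. Then take $\lambda>\lambda_0$ so close to $\lambda_0$ that $-K_M-\lambda L-tD$ is ample, and take $r$ sufficiently divisible.

It therefore suffices to prove that (iv) and \eqref{klt} together imply (i).

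First, $\beta\ge0$ on $\cV$. Otherwise Proposition \ref{find}(c) gives a sharp $v$ with $\beta(v)<0$. Then $\beta<0$ at some integral point of the cone $U$ of Proposition \ref{fg}. This contradicts (iv).

Now let $\phi\in\cE$ satisfy $\cM(\phi)\le0$, and take $\phi_j\in\cH$ from Theorem \ref{Tru}. By Proposition \ref{key},
\[
\cM(\phi_j)\ge c\Big(\int S\,d\MA(\phi_j)+\int\phi_j\,d\MA(\phi_j)-E(\phi_j)\Big).
\]
The last two terms converge. The measures $\MA(\phi_j)$ converge weakly, and $S$ is nonnegative and lower semicontinuous on $M^{\rm an}$. As $c>0$, we obtain
\[
\int\big(S(v)+\phi(v)-E(\phi)\big)\,d\MA(\phi)(v)\le0.
\]
The measure $\MA(\phi)$ is supported on the closed set of $T$-invariant points, and $\int A\,d\MA(\phi)$ is finite. So it is concentrated on $\cV$, by \eqref{izumi}. Hence some $v\in\cV$ satisfies $E(\phi_v+\phi(v))\le E(\phi)$. Lemma \ref{green} now gives
\[
\phi=\phi_v+\phi(v).
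\]
In particular $0\le\beta(v)=\cM(\phi)\le0$, so both numbers vanish.

It remains to see that $v$ is of product type. We may assume that it is not trivial. It is then sharp, by Proposition \ref{find}(b). On the cone $U$ of Proposition \ref{fg}, the function $\beta$ is linear, nonnegative, and zero at the interior point $v$. So it vanishes on $U$. By (iv), every integral point of $U$ is trivial on $\C(M)^T$. By homogeneity and continuity the same is true of $v$.

Thus $\cM\ge0$ on $\cE$, with equality only at the functions $\phi_v+t$ with $v$ of product type. Theorem \ref{BJ} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{csck}]
A metric of constant scalar curvature implies $K$-polystability (\cite{BDL}). Conversely, suppose that $(M,L)$ is $K$-polystable or, in the nef case, that it is so for special test configurations. Product configurations are special, so the Futaki invariant of $T$ vanishes. Hence $\theta_X=0$ and $N=-(n+1)K_M-\bar RL$. Theorem \ref{main} gives an extremal metric, and its scalar curvature is $\bar R$.
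\end{proof}

\section{Torus actions of complexity one}

In this section we deduce the finite criterion from condition (iv).

\begin{proof}[Proof of Corollary \ref{cone}]
As at the start of Section 3, bigness of $N$ gives $\lambda_0>0$. Since $N$ is nef, $M$ is then a Fano manifold. In particular it is rationally connected, so $\C(M)^T=\C(z)$. The function $z$ defines the pencil, which has no fixed component. If $D$ is a component of the member over $x\in\PP^1$, then $\ord_D$ restricts to a positive multiple of $\ord_x$ on $\C(z)$. So $D$ is not of product type, and the inequality $\beta(D)>0$ is necessary by Theorem \ref{main}.

Next we check that all reduced irreducible members $D$ have the same value of $\beta$. Fix $0\ne s_0\in R_{m,\alpha}$. Every element of $R_{m,\alpha}$ is $fs_0$ with $f\in\C(z)$, and the regularity of $fs_0$ amounts to lower bounds for the orders of $f$ at the points of $\PP^1$. So $R_{m,\alpha}=s_0H^0(\PP^1,Z)$ for a divisor $Z$, whose coefficient at $x$ is $\ord_D(s_0)$. It follows that the values of $\ord_D$ on $R_{m,\alpha}$ are $0,1,\dots,\dim R_{m,\alpha}-1$. The same holds for every ample linearized line bundle. Since $A(D)=1$, no term of \eqref{beta} depends on $D$.

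The stated conditions therefore give $\beta(D)>0$ for every component of every member. Consider a special equivariant test configuration which is not a product, with valuation $v$. The restriction of $v$ to $\C(z)$ is a positive multiple of some $\ord_x$. Take a component $D$ over $x$, and a rational $q>0$ such that $v=q\ord_D$ on $\C(z)$. Then $v-q\ord_D$ is given on $R_{m,\alpha}\setminus\{0\}$ by a linear function of $(m,\alpha)$. So the two valuations have the same graded ring, and the two actions on it differ by an element of the Lie algebra of $T\times\C^*$. The modified Futaki invariant is linear in the action and vanishes on that Lie algebra. Hence $\Fut_X=q\beta(D)>0$. This proves (iv), and Theorem \ref{main} applies.
\end{proof}

\section{The constant $n+1$ is optimal}

In this section we construct unstable toric manifolds which miss the hypothesis of Theorem \ref{main} by an arbitrarily small amount. They satisfy (iii), since all their invariant valuations are of product type. As in Donaldson's unstable surface \cite{D1}, the instability comes from the uneven distribution of the boundary measure.

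\begin{proposition}\label{sharp}
Let $n\ge2$ and $\kappa>n+1$. There is an $n$-dimensional polarized toric manifold $(M,L)$ with $\theta_X=0$ such that $-\kappa K_M-\bar RL$ is big and $(M,L)$ is not $K$-semistable.
\end{proposition}

\begin{proof}
For a rational polytope $P$ let $d\sigma$ be the lattice measure on $\partial P$. Then $\bar R=\sigma(\partial P)/\operatorname{Vol}(P)$. By \cite{D1}, the Futaki invariant of the degeneration given by a rational piecewise linear convex function $u$ is a positive multiple of
\[
\mathcal F_P(u)=\int_{\partial P}u\,d\sigma-\bar R\int_Pu .
\]

Fix $t$ with $n+1<n(1+t)<\kappa$. For large integers $q$ choose rational numbers $a=a(q)>0$ with $a^{n-1}/q^{n-2}\to t$. Then $a/q\to0$. Let
\[
P=\{(x,y)\in\R^{n-1}\times\R:\ |y|\le1,\ \ |x_i|+q|y|\le q+a\ \text{ for all }i\}.
\]
The two facets $y=\pm1$ have total mass $2^na^{n-1}$. The other facets have support number $q+a$ and total mass $2^n((q+a)^{n-1}-a^{n-1})/q$. The volume is $2^n((q+a)^n-a^n)/(nq)$. Hence
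\[
(q+a)\bar R\to n(1+t)\qquad\text{as }q\to\infty.
\]

Take $u=|x_1|$. The divergence of the vector field $u\cdot(x,y)$ is $(n+1)u$. So the integral of $u$ over the facets with support number $q+a$ is at most $(n+1)(q+a)^{-1}\int_Pu$. Its integral over the facets $y=\pm1$ is at most $2^na^n=o(q^{n-1})$, while $\int_Pu$ has order $q^n$. Therefore
\[
\frac{(q+a)\,\mathcal F_P(u)}{\int_Pu}\le n+1-n(1+t)+o(1).
\]
Fix $q$ so large that $\mathcal F_P(u)<0$ and $(q+a)\bar R<\kappa$.

It remains to make the polytope Delzant. For small rational $\delta>0$ define $P_\delta$ by $|y|\le1$ and
\[
\pm x_i+jy\le q+a-2^i\delta(q^2-j^2),\qquad 1\le i\le n-1,\quad j\in\Z,\ |j|\le q.
\]
The resulting bound for $|x_i|$ is a concave function of $y$, whose slope drops by one at each point $y=2^i\delta(2j+1)$ with $-q\le j<q$. These points are distinct for different $i$. So the normals at a vertex consist of one vector $(\pm e_i,j_i)$ for each $i$, together with either $(0,\pm1)$ or one vector $(\pm e_i,j_i+1)$ with the same sign. They form a basis of $\Z^n$. Thus $P_\delta$ is Delzant, and a multiple of it defines a polarized toric manifold.

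The polytope $P_\delta$ is centrally symmetric, so $\theta_X=0$. As $\delta\to0$ its volume and boundary measure converge to those of $P$. Hence $\mathcal F_{P_\delta}(u)<0$ and $(q+a)\bar R<\kappa$ for small $\delta$. The first inequality shows that the manifold is not $K$-semistable. All support numbers $\lambda_i$ of $P_\delta$ are at most $q+a$. So the second inequality shows that
\[
-\kappa K_M-\bar RL\sim_\R\sum_i(\kappa-\bar R\lambda_i)D_i
\]
has positive coefficients along all toric divisors, and is therefore big.
\end{proof}

\end{document}
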